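\documentclass{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\def\bC{\mathbf{C}}
\def\oo{\mathfrak{o}}
\def\mm{\mathfrak{m}}
\def\fg{\mathfrak{g}}
\def\cO{\mathscr{O}}
\def\hO{\widehat{\mathscr{O}}}
\def\cX{\mathcal{X}}
\def\cP{\mathcal{P}}
\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}
\def\cB{\mathcal{B}}
\def\bH{\mathbb{H}}
\def\bS{\mathbb{S}}
\def\Qp{\mathbb{Q}_p}
\def\Zp{\mathbb{Z}_p}
\def\RB{R_{\mathrm{B}}}
\def\RD{R_{\mathrm{Dol}}}
\def\MB{M_{\mathrm{B}}}
\def\oB{\omega_{\mathrm{B}}}
\def\oD{\omega_{\mathrm{Dol}}}
\def\HD{\mathrm{H}_{\mathrm{Dol}}}
\def\proet{\textnormal{pro\'et}}
\def\et{\textnormal{\'et}}
\def\hot{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\rR}{R}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
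\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KS}{KS}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{secnumber}[theorem]{}
\numberwithin{equation}{theorem}

\title[Symplectic geometry of parallel transport]{Symplectic geometry of the parallel transport for Higgs bundles over $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Xu's parallel transport is an equivalence between the continuous representations of the geometric fundamental group of a $p$-adic curve and the potentially Deninger--Werner Higgs bundles. We prove that it is an isomorphism of symplectic spaces: near every point, it is a rigid analytic isomorphism of moduli spaces which takes Goldman's form to Hitchin's form. This holds for every reductive group, over every complete algebraically closed $p$-adic field, and also at singular points. It follows that the $p$-adic character variety is a completely integrable system, in which the representations coming from vector bundles form a Lagrangian submanifold. We also show that the correspondence locally conjugates the Galois action on the character variety to a combination of the cyclotomic scaling of the Higgs field and a quadratic Hitchin flow.
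\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\setcounter{subsection}{1}

\begin{secnumber}
Over a compact Riemann surface, the non-abelian Hodge correspondence \cite{Hit87a,Sim92} identifies the character variety with the moduli space of Higgs bundles. Each space carries a holomorphic symplectic form, due to Goldman \cite{Gol} and Hitchin \cite{Hit87b} respectively. The correspondence does not match them. It is only real analytic, and the two forms belong to different complex structures of a hyperk\"ahler metric.

The $p$-adic theory began with Faltings \cite{Fal05} and Deninger--Werner \cite{DW}, and was developed by Abbes--Gros--Tsuji \cite{AGT}. For a curve of genus $\ge 2$ over a finite extension of $\Qp$, Xu proved that continuous $\mathbb{C}_p$-representations of the geometric fundamental group are equivalent to \textit{potentially Deninger--Werner} Higgs bundles (\cite{Xu} theorem 1.1.7). His functor is the restriction of an equivalence between pro-\'etale vector bundles and Higgs bundles, which Heuer constructed for all smooth proper rigid spaces (\cite{Heu25}, see also \cite{XZ}). Heuer and Xu \cite{HX} showed that, for curves, the two moduli v-stacks are twisted forms of each other over the Hitchin base. They deduced that the correspondence is a homeomorphism on points and that the locus of representations is open.

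In this article, we strengthen Xu's equivalence to an isomorphism of symplectic analytic spaces. Thus the $p$-adic correspondence preserves a structure which the complex one does not.
\end{secnumber}

\begin{secnumber}\label{sss:setting}
Let $\bC$ be a complete algebraically closed extension of $\Qp$, with valuation ring $\oo$ and maximal ideal $\mm$. Let $X$ be a connected smooth projective curve of genus $\ge2$ over $\bC$, let $x\in X(\bC)$, and set $\pi=\pi_1(X,x)$. We write $\Omega=\Omega^1_X(-1)$ and $T=\Omega^\vee$.

We fix a flat lifting $\cX$ of the pointed curve $(X,x)$ over $\mathrm{B}^+_{\mathrm{dR}}/\xi^2$. We also fix a homomorphism $\Exp:\bC\to 1+\mm$ which is a section of $\log$ and extends the exponential series. These choices define the fully faithful exact tensor functor
\[
\bH=\bH_{\cX,\Exp}:\mathbf{Rep}(\pi,\bC)\to \mathrm{HB}(X)
\]
from continuous representations to Higgs bundles $(E,\theta:E\to E\otimes\Omega)$. It is reviewed in \S~\ref{s:review}. Its values are semi-stable of degree zero (\cite{Xu} theorem 1.1.9, \cite{HX} proposition 9.3.2), and the fibre of $\bH(\rho)$ at $x$ is the space of $\rho$.
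\end{secnumber}

\begin{secnumber}\label{sss:moduli}
Let $G$ be a connected reductive group over $\bC$, and $\kappa$ a non-degenerate invariant symmetric form on its Lie algebra $\fg$. We consider two rigid spaces with an action of $G$.
\begin{itemize}
\item The space $\RB$ of continuous homomorphisms $\pi\to G$. It is open in the representation variety of the discrete surface group (\ref{sss:RB}).
\item Simpson's space $\RD$ of $G$-Higgs bundles with a frame at $x$, all of whose associated Higgs bundles are semi-stable of degree zero. It is the analytification of a scheme, and a closed embedding of groups induces a closed embedding of these schemes (\cite{Sim94} \S~9).
\end{itemize}
Let $A$ be an \textit{Artin algebra}, that is, a finite local $\bC$-algebra. Being an exact tensor functor, $\bH$ defines a $G(A)$-equivariant injection $\RB(A)\to\RD(A)$. Applied to $A[\varepsilon]$, it defines a map $d\bH$ on tangent vectors at $A$-points.

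A tangent vector at $\rho\in\RB(A)$ has a class in $\rH^1(\pi,\fg_\rho)$. A tangent vector at $(E,\theta)\in \RD(A)$ has a class in the Higgs cohomology $\HD^1(\fg_E)$. The formula $\int\kappa(\alpha\cup\beta)$, with the trace maps
\[
\textstyle\int:\rH^2(\pi,\bC)\xrightarrow{\sim}\bC(-1),\qquad
\int:\HD^2(\cO_X)=\rH^1(X,\Omega)\xrightarrow{\sim}\bC(-1),
\]
defines \textit{Goldman's form} $\oB$ and \textit{Hitchin's form} $\oD$. Both take values in $A(-1)$. The relative sign of the two traces is fixed in \ref{sss:trace}. Our main theorem is the following.
\end{secnumber}

\begin{theorem}[\ref{sss:proof-i}, \ref{sss:proof-ii}]\label{t:main}
\textnormal{(i)} Every point of $\RB(\bC)$ has an open neighbourhood $U$ with an open immersion of rigid spaces $U\to\RD$ which induces $\bH$ on $A$-points, for every Artin algebra $A$.

\textnormal{(ii)} For every Artin algebra $A$ and all tangent vectors $\alpha,\beta$ at a point of $\RB(A)$, we have
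\[
\oD(d\bH(\alpha),d\bH(\beta))=\oB(\alpha,\beta).
\]
\end{theorem}

In the situation of \cite{Xu}, the equivalence is therefore a locally analytic symplectomorphism from the moduli of representations onto the moduli of potentially Deninger--Werner Higgs bundles. No smallness, irreducibility or smoothness of the spectral curve is assumed, and $p$ is arbitrary.

\begin{rem}
(i) Assertion (i) refines the homeomorphism of \cite{HX}, which is the closest earlier result. The moduli stacks of \textit{loc.\ cit.} are defined on perfectoid test objects. For assertion (ii), we need to know that the Taylor expansion of the map on points is the functor itself, evaluated on Artin algebras. Over the complex numbers there are also formal isomorphisms between the two moduli spaces (\cite{Sim94} \S~10), but they are not the Taylor expansions of the correspondence.

(ii) Assertion (i) cannot be made global: already in rank one, $\bH$ is not a morphism of rigid spaces \cite{Heu24}.

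(iii) Goldman's form on $p$-adic deformation spaces was studied by Pappas \cite{Pap}.

(iv) For $\GL_n$, the theorem extends to projective varieties of any dimension with a projective lifting (proposition \ref{p:higher}). We do not address Faltings' question on the surjectivity of $\bH$, and our results are independent of it.
\end{rem}

\begin{secnumber}\label{sss:hitchin}
The theorem has global consequences which do not involve $\Exp$. Let $\MB$ be the quotient by $G$ of the locus in $\RB$ of irreducible representations whose centralizer is the centre of $G$. It is a smooth rigid space on which $\oB$ is symplectic \cite{Gol}. We choose a generator of $\Zp(1)$ and suppress Tate twists.

Let $F$ be a homogeneous invariant polynomial of degree $k\ge1$ on $\fg$, and $\mu\in\rH^1(X,T^{k-1})$. For a representation $\rho$ with $\bH(\rho)=(E,\theta)$, we set
\[
h_{F,\mu}(\rho)=\textstyle\int\mu\cdot F(\theta).
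\]
These are the coordinates of the Hitchin map on the Betti side, which Heuer showed to be rigid analytic \cite{Heu22}. We write $h_\mu$ for $h_{F,\mu}$ when $F(y)=\frac12\kappa(y,y)$.
\end{secnumber}

\begin{theorem}[\S~\ref{ss:hitchin}]\label{t:integrable}
\textnormal{(i)} The functions $h_{F,\mu}$ commute for Goldman's Poisson bracket. They form a completely integrable system on $\MB$: the Hitchin base and all non-empty fibres have dimension $\frac12\dim\MB$.

\textnormal{(ii)} The representations with zero Higgs field form a smooth closed Lagrangian subspace of $\MB$.

\textnormal{(iii)} There is a rigid analytic vector field $e_\cX$ on the whole of $\MB$, independent of $\Exp$, which $\bH$ takes to the generator of the scaling $\theta\mapsto t\theta$. The $1$-form $\lambda_\cX=\oB(e_\cX,-)$ satisfies
\[
d\lambda_\cX=\oB,\qquad \lambda_{\cX+\mu}=\lambda_\cX+dh_\mu\quad(\mu\in\rH^1(X,T)).
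\]
\end{theorem}

In the situation of \cite{Xu}, the representations in (ii) are the irreducible ones among those constructed by Deninger and Werner. The dependence of the correspondence on $\cX$, which (iii) expresses by a Hamiltonian, was studied from another point of view by Pan and Yu \cite{PY}.

\begin{secnumber}\label{sss:galois}
Suppose that $(X,x)$ and $G$ are defined over a closed subfield $K\subset\bC$ whose algebraic closure is dense in $\bC$. We make no assumption on the residue field or the value group of $K$.

The group $G_K=\Gal(\overline K/K)$ acts on $\pi$, and on $\RB(\bC)$ by $\sigma\rho=\sigma\circ\rho\circ\sigma^{-1}$. It also acts on $\RD(\bC)$. Because of the Tate twist, this second action is the conjugation of coefficients followed by $\theta\mapsto\chi(\sigma)^{-1}\theta$, where $\chi$ is the cyclotomic character. Finally, $G_K$ moves the lifting by a cocycle
\[
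\mu(\sigma)=\sigma\cX-\cX\in\rH^1(X,T(-x)).
\]
For small $\mu$, let $\varphi_\mu$ be the map which reglues a Higgs bundle by $\exp(\theta(\mu))$ (\ref{sss:flow}). It lifts to $\RD$ the time-one Hamiltonian flow of $h_\mu$.
\end{secnumber}

\begin{theorem}[\ref{sss:proof-galois}]\label{t:galois}
Every point of $\RB(\bC)$ has a neighbourhood $U$ such that, for all $\rho\in U(\bC)$ and all $\sigma$ in some open subgroup of $G_K$,
\[
\bH(\sigma\rho)=\varphi_{\mu(\sigma)}\bigl(\sigma\,\bH(\rho)\bigr).
\]
\end{theorem}

\begin{coro}[\ref{sss:proof-sen}]\label{c:sen}
Suppose that $K$ is finite over $\Qp$ and that $\cX$ is the base change of $X$ along $K\to\mathrm{B}^+_{\mathrm{dR}}/\xi^2$. Then every point of $\RB(\bC)$ has an affinoid neighbourhood $U$ on which $\bH$ is equivariant for an open subgroup of $G_K$. The Sen operator of the semi-linear representation $\cO(U)$ is the derivation which generates the scaling of the Higgs field. On $\MB$, it induces the Liouville field $e_\cX$.
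\end{coro}

The relation between the cyclotomic character and the scaling of Higgs fields is the source of the nilpotence theorem of Liu--Zhu \cite{LZ}. When $X$ is a fibre of a family of curves, $\mu$ is given by the Kodaira--Spencer map \eqref{eq:KS}. Theorem \ref{t:galois} then says that the local monodromy of the family acts on the character variety through quadratic Hitchin flows. This is a $p$-adic counterpart of Chen's description of the non-abelian Kodaira--Spencer map \cite{Chen}.

\begin{secnumber}
The proofs go as follows. The correspondence twists a Higgs bundle by a pro-\'etale line bundle on its spectral curve $Z$. We characterize this line bundle by its holonomy along \'etale paths of $Z$: among the line bundles with a given logarithm, it is the only one whose holonomy lies in the subgroup $\Exp(\bC)$ of $1+\mm$. This subgroup is open, so the condition is stable under small analytic deformations, even when $Z$ degenerates. It is also insensitive to nilpotents.

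These two facts give theorem \ref{t:main}(i). Deforming also the lifting, we obtain theorem \ref{t:galois}. Once we know that the differential of the correspondence is its effect on extensions, theorem \ref{t:main}(ii) becomes a comparison of Yoneda products.
\end{secnumber}

\begin{secnumber}
Section \ref{s:review} describes the correspondence in terms of holonomy. Section \ref{s:families} treats families. Section \ref{s:symplectic} compares the symplectic forms and proves theorem \ref{t:integrable}. Section \ref{s:galois} concerns the Galois action.
\end{secnumber}

\subsection{Notations and conventions}

\begin{secnumber}
We identify proper $\bC$-schemes with their analytifications. We denote by $\nu:(X_{\proet},\hO)\to(X_{\et},\cO)$ the projection. For a connected proper rigid space $Z$, we denote by $\widetilde Z$ its universal pro-finite \'etale cover. A representation $\rho$ of $\pi$ defines, by descent from $\widetilde X$, a vector bundle $V_\rho$ on $X_{\proet}$.

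For a Higgs bundle $E$, we denote by $\HD^i(E)$ the hypercohomology of $E\to E\otimes\Omega$. We regard an object over an Artin algebra $A$ as an object over $\bC$ with a flat action of $A$. An \textit{Artin point} of a rigid space is a point with values in an Artin algebra. We fix a closed embedding $G\subset\GL_n$.
\end{secnumber}

\section{Review on the $p$-adic Simpson correspondence}\label{s:review}

\subsection{Results from $p$-adic Hodge theory}

\begin{secnumber}\label{sss:primitive}
Let $Z$ be a connected proper rigid space over $\bC$, possibly singular. By the primitive comparison theorem (\cite{Sch13} theorem 5.1, \cite{Sch12} theorem 3.17), the map
\[
\rH^i(Z_{\et},\mathbb{Z}/p^m)\otimes\oo\to\rH^i(Z_{\et},\cO^+/p^m)
\]
is an almost isomorphism. We pass to the limit over finite \'etale covers. It follows that $\oo/p^m\to\rH^0(\widetilde Z,\cO^+/p^m)$ is an almost isomorphism and that $\rH^1(\widetilde Z,\cO^+/p^m)$ is almost zero. Hence, for every affinoid $\bC$-algebra $A$,
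\begin{equation}\label{eq:vanishing}
\rH^0(\widetilde Z,\hO\hot A)=A,\qquad \rH^1(\widetilde Z,\hO\hot A)=0.
\end{equation}
The natural maps $\rH^i(\pi,\rho)\to\rH^i(X_{\proet},V_\rho)$ respect cup products. They are bijective for $i\le1$ by \eqref{eq:vanishing}. For $i=2$ and trivial $\rho$, they are bijective because $X$ is a $K(\pi,1)$.
\end{secnumber}

\begin{secnumber}\label{sss:sen}
Let $V$ be a vector bundle on $X_{\proet}$, or the sheaf $V_\rho$ attached to a continuous homomorphism $\rho:\pi\to\GL_n(A)$ with $A$ affinoid. It carries a functorial $\hO$-linear \textit{geometric Sen operator} $\theta_V:V\to V\otimes\Omega$ (\cite{RC} theorem 1.0.3). For vector bundles, we use the following properties (\textit{loc.\ cit.} and \cite{Heu25}).
\begin{itemize}
\item The operator $\theta_V$ satisfies the Leibniz rule for tensor products.
\item It vanishes if and only if $V=\nu^*E$ for a vector bundle $E$, and then $E=\nu_*V$.
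\item The sheaves $\rR^i\nu_*V$ are coherent and vanish for $i\ge2$.
\end{itemize}
Moreover, $\rR^1\nu_*\hO=\Omega$, and this identification takes the Kummer class of a unit $u$ to $d\log u$.
\end{secnumber}

\begin{secnumber}\label{sss:HT}
The lifting $\cX$ defines the \textit{Higgs--Tate torsor} $\cP$ under $\nu^*T$ (\cite{AGT} II.10, \cite{Heu25} \S~2). Its class maps to $1\in\rH^0(X,T\otimes\rR^1\nu_*\hO)$. The lifting of $x$ gives a point of the fibre $\cP_x$. We call a point of the fibre of a torsor at $x$ a \textit{frame}.

Pointed liftings form a torsor under $\rH^1(X,T(-x))$, the group of framed $T$-torsors on $X$. We normalize this action so that the framed torsor of $\cX+\mu$ is $\cP+\nu^*\mu$ (cf.\ \cite{XZ} \S~2.2).
\end{secnumber}

\subsection{The holonomy of the twisting line bundle}

The use of a line bundle on the spectral curve goes back to Faltings and Heuer. Its logarithmic description below is close to the Simpson gerbe of Bhatt--Zhang (see \cite{Bha}).

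\begin{secnumber}\label{sss:spectral}
Let $B$ be a commutative $\cO_X$-algebra which is locally free of finite rank. We set $\cB=\nu^*B$ and write $q:Z=\Spec B\to X$. Every connected component of $Z$ meets the finite set $Z_x=q^{-1}(x)$. Let $\Pi$ be the \'etale fundamental groupoid of $Z$ with set of base points $Z_x$.

An element $u$ of a commutative Banach algebra is \textit{topologically unipotent} if $u^{p^k}\to1$. Such elements form subsheaves $\cU_B\subset\cB^\times$ and $\cU_Z\subset\hO_Z^\times$. Restriction to $Z$ maps the first of the following exact sequences to the second:
\begin{equation}\label{eq:log}
\begin{aligned}
&0\to q_*\mu_{p^\infty}\to\cU_B\xrightarrow{\log}\cB\to0,\\
&0\to q_*\mu_{p^\infty}\to q_*\cU_Z\xrightarrow{\log}q_*\hO_Z.
\end{aligned}
\end{equation}
To see the surjectivity, note that $\exp(p^ky)$ converges for large $k$. Its $p^k$-th roots form a finite \'etale algebra over $\cB$, which splits locally on $X_{\proet}$ since $q$ is finite.
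\end{secnumber}

\begin{secnumber}\label{sss:holonomy}
By \eqref{eq:vanishing}, the sections of an $\hO_Z$-torsor over the universal cover of a component of $Z$ form a $\bC$-torsor. Since $\mu_{p^\infty}$-torsors on this cover are trivial, the sections of a $\cU_Z$-torsor form a $(1+\mm)$-torsor. Evaluating these sections defines a parallel transport along \'etale paths.

By descent, $\cU_Z$-torsors with a frame at each point of $Z_x$ have no automorphisms, and they are classified by continuous homomorphisms $\Pi\to1+\mm$. The same holds for $\hO_Z$-torsors and homomorphisms $\Pi\to\bC$. In particular, restriction to $Z$ attaches to a framed $\cU_B$-torsor $L$ its \textit{holonomy}
\[
\psi_L:\Pi\to1+\mm.
\]
It depends only on the restriction of $L$ to $Z_{\mathrm{red}}$.

Let $\tau:T\to B$ be a linear map. Let $P=\tau_*\cP$ be the induced framed $\cB$-torsor, and $e:\Pi\to\bC$ its holonomy. A \textit{framed lift} of $P$ is a framed $\cU_B$-torsor $L$ with an isomorphism of framed torsors $\log_*L\simeq P$.
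\end{secnumber}

\begin{lemma}\label{l:lifts}
Framed lifts of $P$ have no non-trivial automorphisms. The map $L\mapsto\psi_L$ is a bijection from their isomorphism classes to the continuous homomorphisms $\psi:\Pi\to1+\mm$ with $\log\psi=e$.
\end{lemma}

\begin{proof}
By \eqref{eq:log}, we have $\cU_B=\cB\times_{q_*\hO_Z}q_*\cU_Z$. Let $N$ be a $\cU_Z$-torsor lifting the restriction $P_Z$ of $P$. The sheaf $P\times_{q_*P_Z}q_*N$ is locally non-empty because $\rR^1q_*\mu_{p^\infty}=0$. It is therefore a $\cU_B$-torsor lifting $P$.

This construction is quasi-inverse to restriction to $Z$. It matches the frames of $L$ above the frame of $P$ with the frames of $N$ along $Z_x$ above those of $P_Z$. We conclude by \ref{sss:holonomy}.
\end{proof}

\begin{definition}\label{d:normalized}
A framed lift is \textit{normalized} if its holonomy takes values in the subgroup $\Exp(\bC)\subset1+\mm$.
\end{definition}

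Since $\log:\Exp(\bC)\to\bC$ is bijective, $P$ has exactly one normalized lift, the one with holonomy $\Exp\circ e$. We denote this lift, and the associated invertible $\cB$-module, by $\cL(B,\tau)$.

\begin{secnumber}\label{sss:S}
By uniqueness, $\cL(B,\tau)$ commutes with extension of scalars along homomorphisms $B\to B'$. For the same reason, there is a canonical isomorphism
\[
\cL(B\otimes B',\tau\otimes1+1\otimes\tau')=\cL(B,\tau)\otimes_{\hO}\cL(B',\tau').
\]
Let $(E,\theta)$ be a Higgs bundle. Choose $(B,\tau)$ and an action of $B$ on $E$ for which $\tau$ acts by $\theta$. For example, one can take $B_f=\Sym T/(f)$, where $f$ is the characteristic polynomial of $\theta$. We set
\[
\bS(E,\theta)=\nu^*E\otimes_{\cB}\cL(B,\tau).
\]
Any two choices of $B$ receive a map from a common $B_f$, so the result does not depend on $B$. Thus $\bS$ is an exact tensor functor. It agrees with $\nu^*$ when $\theta=0$, and the frame identifies $\bS(E,\theta)_x$ with $E_x$.

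Locally, $\cL(B,\tau)$ is the exponential of $\tau$ times a Kummer cocycle. Its Sen operator is therefore $\tau$, with the sign convention of \cite{Heu25}. As in \textit{loc.\ cit.}, it follows from \ref{sss:sen} that $\bS$ is an equivalence onto the vector bundles on $X_{\proet}$. A quasi-inverse sends $V$ to $\nu_*(V\otimes_{\cB}\cL(B_f,\tau)^{-1})$, where $f$ is the characteristic polynomial of $\theta_V$. We put
\[
\bH(\rho)=\bS^{-1}(V_\rho).
\]
\end{secnumber}

\begin{secnumber}
Let us check that this is the usual correspondence. For $B=B_f$, Heuer twists by $\Exp_{\mathbf P}([P])$, where $\mathbf P$ is the rigid Picard group of $\cB$ (see \cite{XZ} \S~2.1). The topologically $p$-torsion subgroup $\widehat{\mathbf P}$ classifies $\cU_B$-torsors. It is an extension of $\rH^1(X_{\proet},\cB)$ by $\rH^1(Z,\mu_{p^\infty})$.

By Fargues' theorem \cite{Far}, this extension is in a unique way a pullback of
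\[
\log:\rH^1(Z,\Zp)\otimes(1+\mm)\to\rH^1(Z,\Zp)\otimes\bC.
\]
The map $\Exp_{\mathbf P}$ is the section induced by $1\otimes\Exp$ (\cite{Xu} proposition A.1.2, \cite{Heu25} theorem 3.20). Restriction to $Z$ makes sense on perfectoid test objects, so it defines a morphism of rigid groups $\widehat{\mathbf P}\to\rH^1(Z,\Zp)\otimes(1+\mm)$. This morphism commutes with $\log$ and is the identity on torsion. It is thus the morphism in Fargues' theorem.

Hence $\Exp_{\mathbf P}([P])$ has holonomy $\Exp\circ e$ along loops, and it is isomorphic to $\cL(B,\tau)$. The two constructions therefore agree on isomorphism classes over every Artin algebra. For the comparison with the twisted inverse images used in \cite{Xu}, see \cite{XZ} \S~2.1.
\end{secnumber}

\section{Parallel transport in families}\label{s:families}

\subsection{Germs}

\begin{secnumber}\label{sss:shrink}
Let $S=\Spa A$ be an affinoid space over $\bC$, possibly non-reduced, and $s\in S(\bC)$. Let $f_1,\dots,f_r$ generate the ideal of $s$. The rational subsets
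\[
S_m=\Spa A_m=\{|f_1|,\dots,|f_r|\le|p^m|\}
\]
form a basis of neighbourhoods of $s$. \textit{Shrinking $S$} means replacing it by some $S_m$.

Let $M$ be a Banach space. An element of $M\hot A$ which vanishes at $s$ has the form $\sum f_jy_j$. Its norm in $M\hot A_m$ therefore tends to zero, where $A_m=A\langle f_j/p^m\rangle$ carries the quotient norm.
\end{secnumber}

\begin{lemma}\label{l:extend}
Let $D$ be a commutative Banach $A$-algebra whose underlying module is $M\hot A$. Let $y\in D$, and let $u$ be a topologically unipotent element of the fibre $D_s$ with $\log u=y(s)$. After shrinking $S$, there is a topologically unipotent $\widetilde u\in D$ with $\widetilde u(s)=u$ and $\log\widetilde u=y$. Any two such elements agree after further shrinking.
\end{lemma}

\begin{proof}
Let $u'$ be any lift of $u$. Choose $k$ such that $u^{p^k}$ is very close to $1$. After shrinking, so is $u'^{p^k}$, and $u'$ is topologically unipotent. The element $y-\log u'$ vanishes at $s$. After shrinking again, $\widetilde u=u'\exp(y-\log u')$ is defined and has the required properties.

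The ratio of two solutions has logarithm zero and equals $1$ at $s$. After shrinking, it lies in a ball around $1$ on which $\log$ is injective.
\end{proof}

\begin{secnumber}\label{sss:RB}
Write $\pi$ as the profinite completion of a surface group $\Gamma$. We define $\RB$ as the union of the open affinoids of $\Hom(\Gamma,G)^{\mathrm{an}}$ over which the universal representation extends continuously to $\pi$.

It contains every continuous $\bC$-point. Indeed, let $\rho:\Gamma\to\GL_n(A)$ be a homomorphism such that $\rho_s$ is continuous. A subgroup $\Gamma'$ of finite index is mapped by $\rho_s$ into $1+p\mathrm M_n(\oo)$. As $\Gamma'$ is finitely generated, after shrinking we have $\rho(\Gamma')\subset1+p\mathrm M_n(A_0)$ for a ring of definition $A_0$. The image of $\Gamma'$ modulo $p^k$ is a finitely generated nilpotent torsion group, hence is finite. So $\rho$ extends continuously to $\pi$.
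\end{secnumber}

\subsection{Variation of the holonomy}

\begin{secnumber}\label{sss:family}
Let $B$ be a commutative $\cO_{X\times S}$-algebra whose underlying module is the pullback of a vector bundle $B_0$ on $X$. For a quasi-compact $W\in X_{\proet}$, we consider the Banach algebra $\cB_S(W)=(\nu^*B_0)(W)\hot A$.

A \textit{family of framed torsors} $L$ consists of:
\begin{itemize}
\item a finite covering $(W_a)$ of $X$ by affinoid perfectoid objects of $X_{\proet}$, and a point of $W_1$ above $x$;
\item a cocycle of topologically unipotent elements $u_{ab}\in\cB_S(W_a\times_XW_b)$;
\item a topologically unipotent element $\ell\in B_{0,x}\otimes A$, which gives the frame in the trivialization over $W_1$.
\end{itemize}
For an Artin point $t$ of $S$, the algebra $B_t$ is finite locally free over $\cO_X$, and these data define a framed $\cU_{B_t}$-torsor $L_t$.
\end{secnumber}

\begin{prop}\label{p:holonomy}
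Let $\Lambda\subset1+\mm$ be the subgroup generated by $1+p^2\oo$ and the values of $\psi_{L_s}$. Then $\Lambda/(1+p^2\oo)$ is finite. After shrinking $S$, the holonomy of $L_t$ takes values in $\Lambda$ for every Artin point $t$ of $S$.
\end{prop}

\begin{proof}
The group $(1+\mm)/(1+p^3\oo)$ is discrete and torsion, and the fundamental groupoid is compact. So the values of $\psi_{L_s}$ generate a finite subgroup $\Delta$ of this group. This proves the first assertion. Since holonomy depends only on the reduced spectral curve, it suffices to prove the second for $t\in S(\bC)$.

Let $Z=\Spec B\to X\times S$. The cocycle $(u_{ab})$ defines a torsor $\overline N$ under $(\cO^+/p^3)^\times$ on the diamond $Z^\diamond$, with a frame above $\{x\}\times S$. Reducing the holonomy of $L_s$ modulo $p^3$, we obtain:
\begin{itemize}
\item[(a)] a finite \'etale $\Delta$-torsor $Z'_s\to Z_s$, with a section above $x$;
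\item[(b)] a $\Delta$-equivariant map $Z'_s\to\overline N_s$ which takes this section to the frame.
\end{itemize}
The map (b) is given by finitely many sections of $\cO^+/p^3$ on the spaces $W_a\times_XZ'_s$. They are subject to finitely many equations on quasi-compact and quasi-separated spaces.

Now $Z_s^\diamond$ is the limit of the $(Z\times_SS_m)^\diamond$. Finite \'etale covers, their sections, and sections of $\cO^+/p^3$ commute with this limit (\cite{Sch17} \S\S~11, 14). Hence (a) and (b) extend to $Z$ after shrinking $S$. We denote the extended cover by $Z'\to Z$.

Let $t\in S(\bC)$, and consider the universal cover of a component of $Z_t$. On it, choose a section of $Z'_t$ and a section of the $\cU_{Z_t}$-torsor induced by $L_t$. Their images in $\overline N_t$ differ by a section of $(\cO^+/p^3)^\times$. By \ref{sss:primitive}, this section is constant modulo $p^2$. Thus $\psi_{L_t}$ is congruent modulo $p^2$ to the holonomy of the $\Delta$-torsor $Z'_t$, and so it takes values in $\Lambda$.
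\end{proof}

\begin{coro}\label{c:family}
Let $\tau:T\to B$ be a linear map over $X\times S$. After shrinking $S$, there is a family of framed torsors $L$ such that $L_t=\cL(B_t,\tau_t)$ for every Artin point $t$ of $S$.
\end{coro}

\begin{proof}
Choose a covering $(W_a)$ and sections $c_a\in\cP(W_a)$ such that each $\tau_s(c_a)$ lifts to a section of $\cL(B_s,\tau_s)$. These lifts give a cocycle whose logarithm is $\tau_s(c_a-c_b)$.

By lemma \ref{l:extend}, its terms extend to elements $u_{ab}$ with $\log u_{ab}=\tau(c_a-c_b)$. By the uniqueness in that lemma, they form a cocycle after shrinking. We extend the frame in the same way. Each $L_t$ is then a framed lift of $\tau_{t*}\cP$.

The lift $L_s$ is normalized and $1+p^2\oo\subset\Exp(\bC)$. So the group $\Lambda$ of proposition \ref{p:holonomy} is contained in $\Exp(\bC)$. After shrinking, every $L_t$ is therefore normalized.
\end{proof}

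\subsection{From families of Higgs bundles to families of representations}

\begin{prop}\label{p:family}
Let $(E,\theta)$ be a family of Higgs bundles of rank $n$ over $S$, framed at $x$. Suppose that its fibre at $s$ is in the essential image of $\bH$. After shrinking $S$, there is a continuous homomorphism $\rho:\pi\to\GL_n(A)$ such that $\bH(\rho_t)\simeq(E_t,\theta_t)$, as framed Higgs bundles over $t$, for every Artin point $t$.
\end{prop}

\begin{proof}
Let $B$ be the quotient of $\Sym T$ by the characteristic polynomial of $\theta$. Its underlying module is pulled back from $\bigoplus_{i<n}T^i$. Take $L$ as in corollary \ref{c:family}. We may assume that each $W_a$ lies over an affinoid $X_a\subset X$ such that $E$ is free on $X_a\times S$.

Glue the pullbacks of $E$ to the $W_a$ by the action of the $u_{ab}$. This gives a locally free $\hO\hot A$-module $V$ with $V_t=\bS(E_t,\theta_t)$ for every Artin point $t$. We claim that, after shrinking, $V$ is free on $\widetilde X$.

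By assumption, $V_s$ has a basis over $\widetilde X$. Lift it to each of the affinoid perfectoid objects $W_a\times_X\widetilde X$. After shrinking, the lifts are bases. By \ref{sss:shrink}, we may assume that their transition matrices satisfy
\[
g_{ab}\in1+p^k\mathrm M_n(\hO^+\hot A_0)
\]
with $k=3$, where $A_0$ is a ring of definition.

Given such a cocycle with $k\ge3$, the matrices $p^{-k}(g_{ab}-1)$ form an additive cocycle modulo $p^k$. The first \v Cech cohomology of $\cO^+/p^k$ on $\widetilde X$ is almost zero (\ref{sss:primitive}), and $A_0$ is flat over $\oo$. So $p$ times this cocycle is, modulo $p^k$, the coboundary of matrices $y_a$ with entries in $\hO^+(W_a\times_X\widetilde X)\hot A_0$. Changing the bases by the matrices $1+p^{k-1}y_a$ replaces $k$ by $2k-2>k$. The process converges, and the claim follows.

By \eqref{eq:vanishing}, $V(\widetilde X)$ is a free $A$-module of rank $n$, and its formation commutes with base change to Artin points. Evaluation at the base point and the frames identify it with $A^n$. The action of $\pi$ on it is the required $\rho$.
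\end{proof}

\begin{secnumber}\label{sss:proof-i}
\textit{Proof of theorem \ref{t:main}\textnormal{(i)}.} Suppose first that $G=\GL_n$. Let $\rho_0\in\RB(\bC)$ and $s=\bH(\rho_0)$. Apply proposition \ref{p:family} to the universal family near $s$. We obtain an affinoid neighbourhood $S\subset\RD$ of $s$ and a morphism $\Phi:S\to\RB$ with $\bH\circ\Phi=\mathrm{id}$ on Artin points.

Since $\bH$ is injective on Artin points, $\Phi(s)=\rho_0$. If $\rho$ is an Artin point centred at $\rho_0$, then $\bH(\rho)$ is centred at $s$, and injectivity gives $\Phi(\bH(\rho))=\rho$. Hence $\Phi$ induces an isomorphism of completed local rings at $s$. It is therefore an isomorphism between open neighbourhoods of $s$ and $\rho_0$, and its inverse is the required open immersion.

For general $G$, the spaces $\RB$ and $\RD$ are closed in the corresponding spaces for $\GL_n$. Their Artin points are exact tensor functors on $\mathbf{Rep}(G)$, with a trivialization of the fibre at $x$. By \eqref{eq:vanishing}, the essential image of $\bH$ is closed under extensions. So $\bH$ is a bijection between the Artin points of these two closed subspaces centred at $\rho_0$ and at $s$. Their ideals thus correspond under $\Phi$ after completion, and hence on a neighbourhood. \qed
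\end{secnumber}

\section{Comparison of the symplectic forms}\label{s:symplectic}

\subsection{Cup products}

Heuer compares the cohomology of the two sides in \cite{Heu25}. We need the compatibility with products, and give a direct argument.

\begin{prop}\label{p:cup}
For $i=0,1,2$, there are isomorphisms
\[
\phi^i:\HD^i(E)\xrightarrow{\sim}\rH^i(X_{\proet},\bS(E)),
\]
functorial in the Higgs bundle $E$, such that $\phi^1$ is the effect of $\bS$ on extensions. For $\alpha\in\HD^1(E)$ and $\beta\in\HD^1(E')$, we have
\[
\phi^2(\alpha\cup\beta)=\phi^1(\alpha)\cup\phi^1(\beta).
\]
\end{prop}

\begin{proof}
On both sides, the cohomology in degrees $0$ and $1$ is $\Hom(\mathbf 1,-)$ and $\Ext^1(\mathbf 1,-)$, where $\mathbf 1$ is the unit object. This defines $\phi^0$ and $\phi^1$.

Call a Higgs bundle $I$ \textit{acyclic} if $\HD^2(I)$ and $\rH^2(X_{\proet},\bS(I))$ both vanish. Let $M$ be a line bundle of large degree, with zero Higgs field. Then $E\otimes M$ is acyclic. Indeed, the first group is a quotient of $\rH^1(X,E\otimes\Omega\otimes M)$. By \ref{sss:sen}, the second is $\rH^1(X,\rR^1\nu_*\bS(E)\otimes M)$. Two sections generating $M$ give an exact sequence $0\to\cO\to M^{\oplus2}\to M^2\to0$. Tensoring with $E$, we obtain an exact sequence of Higgs bundles
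\begin{equation}\label{eq:efface}
0\to E\to I\to Q\to0
\end{equation}
with $I$ acyclic. On both sides, the second cohomology of $E$ is the cokernel of the map from the first cohomology of $I$ to that of $Q$. Hence $\phi^1$ induces an isomorphism $\phi^2$.

Let $0\to E\to J\to Q'\to0$ be any exact sequence of Higgs bundles. The pushout of $I$ and $J$ under $E$ is a Higgs bundle, and it embeds in an acyclic $I'$ with locally free quotient. Both sequences map to $0\to E\to I'\to I'/E\to0$. It follows that $\phi^2$ does not depend on \eqref{eq:efface}, and that $\phi^2\circ\delta=\delta\circ\phi^1$ for every connecting map $\delta$. Pushing out along a morphism from $E$ proves functoriality.

Finally, let $0\to E\to J\to\mathbf1\to0$ be the extension with class $\alpha$. On both sides, the cup product with $\alpha$ is the connecting map of the tensor product of this sequence with $E'$. The last assertion follows because $\bS$ is an exact tensor functor.
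\end{proof}

\begin{secnumber}\label{sss:trace}
We compute $\phi^2$ on the unit object. The Leray spectral sequence gives an isomorphism
\[
\eta:\rH^2(\pi,\bC)=\rH^2(X_{\proet},\hO)\xrightarrow{\sim}\rH^1(X,\rR^1\nu_*\hO)=\rH^1(X,\Omega).
\]
By the last assertion of \ref{sss:sen}, it takes the \'etale Chern class of a line bundle to its Hodge Chern class, up to a universal sign. It therefore matches the two trace maps up to this sign.

Let $a\in\rH^1(X,\cO)$ and $b\in\rH^0(X,\Omega)$, viewed in $\HD^1(\mathbf1)$. We have $\phi^1(a)=\nu^*a$. The extension defined by $b$ is a module over the square-zero algebra $B=\cO\oplus T$, for which $\cL(B,\tau)$ is the pushout of $\cP$ along $y\mapsto1+y$. Hence $\phi^1(b)=\pm b_*[\cP]$, and this class maps to $\pm b\in\rH^0(X,\rR^1\nu_*\hO)$. Since the spectral sequence is multiplicative,
\[
\eta\,\phi^2(a\cup b)=\eta\bigl(\phi^1(a)\cup\phi^1(b)\bigr)=\pm\,a\cup b.
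\]
These products span $\rH^1(X,\Omega)$. So $\phi^2$ matches the trace maps up to a sign which depends only on conventions. \textit{We normalize the trace on $\rH^2(\pi,\bC)$ so that this sign is $+1$.}
\end{secnumber}

\begin{secnumber}\label{sss:proof-ii}
\textit{Proof of theorem \ref{t:main}\textnormal{(ii)}.} Let $\rho\in\RB(A)$, and let $E$ be the Higgs bundle of rank $n$ over $A$ associated with $\bH(\rho)$. A tangent vector is a deformation $E'$ over $A[\varepsilon]$. Its class is that of the pullback of
\[
0\to\mathscr{E}nd_A(E)\to\mathscr{H}om_A(E,E')\to\mathscr{E}nd_A(E)\to0
\]
along $\mathrm{id}:\mathbf1\to\mathscr{E}nd_A(E)$. The same description holds for representations, and $\bS$ commutes with this construction.

As $G$ is reductive, $\fg_E$ is a direct summand of $\mathscr{E}nd_A(E)$. It follows that, on classes, $d\bH$ is the inverse of
\[
\phi^1:\HD^1(\fg_E)\xrightarrow{\sim}\rH^1(X_{\proet},V_{\fg_\rho})=\rH^1(\pi,\fg_\rho).
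\]
The form $\kappa$ defines a morphism of Higgs bundles $\fg_E\otimes\fg_E\to\mathbf1\otimes_\bC A$, which $\bS$ takes to the corresponding morphism for $\fg_\rho$. By proposition \ref{p:cup} and \ref{sss:trace},
\[
\textstyle\int\kappa(\phi^1\alpha\cup\phi^1\beta)=\int\phi^2\bigl(\kappa(\alpha\cup\beta)\bigr)=\int\kappa(\alpha\cup\beta)
\]
for all $\alpha,\beta\in\HD^1(\fg_E)$. \qed
\end{secnumber}

\subsection{The Hitchin system on the character variety}\label{ss:hitchin}

\begin{secnumber}\label{sss:dolbeault}
We recall the classical facts on the Higgs side, at points whose automorphism group is the centre of $G$ \cite{Hit87b,BR}. The form $\oD$ is symplectic and has weight one for the scaling of $\theta$. The locus $\theta=0$ is smooth and Lagrangian. The Hitchin base has half the dimension of the moduli space, and so does every fibre (\cite{Fal93}, \cite{Gin}).

Let $\nabla F:\fg\to\fg$ be the gradient of $F$ with respect to $\kappa$. Since $\nabla F(\theta)$ commutes with $\theta$, it is a morphism of Higgs bundles $(T^{k-1},0)\to\fg_E$. Let $\beta$ be a tangent vector along which the Higgs field varies locally by $\dot\theta$. Then
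\[
dh_{F,\mu}(\beta)=\textstyle\int\mu\cdot\kappa(\nabla F(\theta),\dot\theta)=\oD\bigl(\nabla F(\theta)_*\mu,\beta\bigr).
\]
Thus $\nabla F(\theta)_*\mu$ is the Hamiltonian vector field of $h_{F,\mu}$. It reglues the Higgs bundle by local automorphisms, so it preserves the Hitchin map. In particular, the Hamiltonian field of $h_\mu$ is $\theta_*\mu$.
\end{secnumber}

\begin{secnumber}\label{sss:global}
We construct the global objects on the Betti side. Let $\Spa A\subset\RB$ be an open affinoid, $\rho$ the universal representation, and $V=V_\rho$. By functoriality, $\theta_V$ is $A$-linear and commutes with base change to Artin points. At an Artin point, it is the image under $\bS$ of the Higgs field. Artin points detect the vanishing of elements of $M\hot A$, so $\theta_V$ is a morphism
\[
\theta_V:\nu^*T\to V_{\fg_\rho}.
\]
Its zero locus is a closed analytic subspace. The element $F(\theta_V)$ lies in $\rH^0(X,\Omega^k)\otimes A$, which recovers the analyticity of $h_{F,\mu}$.

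By \eqref{eq:vanishing}, the sections of the torsor $\theta_{V*}\cP$ over $\widetilde X$ form a torsor under $\fg\otimes A$, with a continuous action of $\pi$. We obtain a class
\begin{equation}\label{eq:euler}
e_\cX=\theta_{V*}[\cP]\in\rH^1(\pi,\fg_\rho).
\end{equation}
These constructions commute with base change and conjugation, so they descend to $\MB$. In particular, $e_\cX$ is a rigid analytic vector field on $\MB$. None of them involves $\Exp$.
\end{secnumber}

\begin{secnumber}
\textit{Proof of theorem \ref{t:integrable}.} Take a slice in $\RB$ transverse to the orbit of a point of $\MB(\bC)$. By theorem \ref{t:main}, $\bH$ maps it, locally and symplectically, onto a transverse slice in $\RD$. It respects the Hitchin maps and the loci where the Higgs field vanishes.

The objects in (i) and (ii) are globally analytic by \ref{sss:global}. The assertions about them can be checked on the local rings at $\bC$-points, where they follow from \ref{sss:dolbeault}.

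For (iii), consider the deformation $(E,(1+\varepsilon)\theta)$ over $\bC[\varepsilon]$. Let $L$ be the product of $\cL(B,\tau)$ with the pushout of $\cP$ along $y\mapsto1+\varepsilon\tau(y)$. It is a framed lift for $(B[\varepsilon],(1+\varepsilon)\tau)$. It is normalized, because the second factor is trivial on the reduced spectral curve. So $\bS$ takes this deformation to the one with class \eqref{eq:euler}, and $e_\cX$ corresponds to the generator of the scaling.

The form $\oD$ is closed of weight one, so Cartan's formula gives $d\lambda_\cX=\oB$. By \ref{sss:HT}, the difference $e_{\cX+\mu}-e_\cX$ is $\theta_{V*}\nu^*\mu=\phi^1(\theta_*\mu)$. By theorem \ref{t:main} and \ref{sss:dolbeault}, this is the Hamiltonian field of $h_\mu$. Hence $\lambda_{\cX+\mu}-\lambda_\cX=dh_\mu$. \qed
\end{secnumber}

\subsection{Varieties of higher dimension}

\begin{secnumber}
Let $Y\subset\mathbb{P}^N_\bC$ be a connected smooth projective variety of dimension $d\ge2$, with a flat lifting $\mathcal Y\subset\mathbb{P}^N$ over $\mathrm B^+_{\mathrm{dR}}/\xi^2$. By \cite{Heu25} theorem 5.1, $\mathcal Y$ and $\Exp$ define an exact tensor equivalence between pro-\'etale vector bundles and Higgs bundles on $Y$. It commutes with pullback along morphisms of liftings.

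We take $G=\GL_n$. On tangent vectors to representations and to Higgs bundles, we consider the form
\[
\textstyle\int_Y\tr(\alpha\cup\beta)\cup c_1(\cO(1))^{d-1}.
\]
\end{secnumber}

\begin{prop}\label{p:higher}
Near every continuous representation of $\pi_1(Y)$, the correspondence is induced by an isomorphism of rigid analytic germs between the moduli of framed representations and the moduli of framed Higgs bundles. This isomorphism preserves the above forms.
\end{prop}

\begin{proof}
Let $X\subset Y$ be a smooth complete intersection curve of genus $\ge2$. By lifting its equations, we obtain a lifting $\cX\subset\mathcal Y$. We take frames at a point of $X$. The map $\pi_1(X)\to\pi_1(Y)$ is surjective, so $\RB(Y)$ is a closed subspace of $\RB(X)$.

Let $E$ be the Higgs bundle on $Y$ attached to a representation $\rho$. The Higgs bundles which come from representations are closed under extensions by \eqref{eq:vanishing}, and restriction to $X$ is fully faithful on them. Hence $E$, once framed, has no automorphisms, and its framed deformation functor is a subfunctor of that of $E|_X$. The algebraic stack of framed Higgs bundles on $Y$ therefore has an analytic germ at $E$, and restriction embeds this germ as a closed subspace of the germ of $\RD(X)$.

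On Artin points, $\bH$ identifies this subspace with $\RB(Y)$. The two germs thus correspond under the isomorphism of theorem \ref{t:main}(i). On both sides, the form on $X$ restricts to the form on $Y$ multiplied by the product of the degrees of the equations of $X$. We conclude by theorem \ref{t:main}(ii).
\end{proof}

\section{Comparison of the Galois actions}\label{s:galois}

In this section, we keep the assumptions of \ref{sss:galois} and keep track of Tate twists. We take the embedding $G\subset\GL_n$ to be defined over $K$.

\subsection{Change of the lifting}

\begin{secnumber}\label{sss:flow}
Let $(X_a)$ be a finite affinoid covering of $X$. Represent each $\mu\in\rH^1(X,T(-x))$ by a \v Cech cocycle $(\mu_{ab})$ which depends linearly on $\mu$. Let $m=(E,\theta)$ vary in an affinoid open subset of $\RD$.

For small $\mu$, the automorphisms $\exp(\theta(\mu_{ab}))$ converge. They commute with $\theta$, form a cocycle, and are the identity at $x$. Regluing $E$ by them defines $\varphi_\mu(m)\in\RD$. The map $\varphi_\mu$ preserves the characteristic polynomial. It is the time-one flow of a vector field with class $\theta_*\mu$, which is the Hamiltonian field of $h_\mu$ (\ref{sss:dolbeault}).
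\end{secnumber}

\begin{prop}\label{p:lifting}
Let $G=\GL_n$ and $m_0\in\RD(\bC)$. For $m$ near $m_0$ and $\mu$ near $0$, there is an isomorphism of framed vector bundles
\[
\bS_{\cX+\mu}(m)\simeq\bS_\cX(\varphi_\mu(m)).
\]
\end{prop}

\begin{proof}
Let $S$ be a small affinoid neighbourhood of $m_0$, and $(B,\tau)$ the spectral algebra of the universal family. Let $L$ be the family of corollary \ref{c:family}, with cocycle $(u_{ab})$. We may assume that $W_a$ lies over $X_a$.

Let $D$ be a small ball in $\rH^1(X,T(-x))$. The cocycle $u_{ab}\exp(\tau(\mu_{ab}))$ defines a family of framed torsors over $S\times D$. Its fibre at $(m,\mu)$ is a framed lift of $\tau_{m*}(\cP+\nu^*\mu)$, and its fibre at $(m_0,0)$ is normalized. By proposition \ref{p:holonomy}, all nearby fibres are normalized. They therefore compute $\bS_{\cX+\mu}(m)$.

On the other hand, twisting $m$ by this cocycle amounts to twisting $\varphi_\mu(m)$ by $(u_{ab})$. As $m$ and $\varphi_\mu(m)$ have the same spectral algebra, the result is $\bS_\cX(\varphi_\mu(m))$.
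\end{proof}

\begin{secnumber}\label{sss:KS}
We make the cocycle $\mu(\sigma)$ explicit. Write $(X,x)$ as the fibre at $y\in S(K)$ of a family of pointed curves over a smooth $\Qp$-variety $S$, with invertible \'etale coordinates $t_1,\dots,t_r$. This is possible because the moduli stack of pointed curves is smooth.

Choose compatible systems $t_i^\flat$ of $p$-power roots of $t_i(y)$, and let $c_i:G_K\to\Zp(1)$ be their Kummer cocycles. The assignment $t_i\mapsto[t_i^\flat]$ lifts $y$ to a point with values in $\mathrm B^+_{\mathrm{dR}}/\xi^2$, and so defines a lifting $\cX$. Since $\sigma[t_i^\flat]=[t_i^\flat](1+c_i(\sigma))$ in this ring, we have
\begin{equation}\label{eq:KS}
\mu(\sigma)=\sum_{i=1}^rc_i(\sigma)\,\KS\Bigl(t_i\frac{\partial}{\partial t_i}\Bigr).
\end{equation}
Here $\KS$ is the Kodaira--Spencer map, with the sign fixed by \ref{sss:HT}. Another choice of lifting changes $\mu$ by a coboundary. In particular, $\mu(\sigma)$ is continuous in $\sigma$ for every $\cX$.
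\end{secnumber}

\subsection{The Galois action near a representation}

\begin{secnumber}\label{sss:proof-galois}
\textit{Proof of theorem \ref{t:galois}.} We may assume that $G=\GL_n$. Let $\rho_0\in\RB(\bC)$ and $m_0=\bH(\rho_0)$. For $m\in\RD(\bC)$, write $\cL_m$ for the normalized lift attached to its spectral algebra. By proposition \ref{p:holonomy} and corollary \ref{c:family}, there is a subgroup $\Lambda\subset\Exp(\bC)$ which contains the holonomy of $\cL_m$ for all $m$ near $m_0$. It is a finite union of cosets of $1+p^2\oo$. So it is stable under an open subgroup of $G_K$, although $\Exp(\bC)$ need not be.

Let $\sigma$ lie in this subgroup, and let $m=\bH(\rho)$ be near $m_0$. By transport of structure, $V_{\sigma\rho}$ is the twist of $\sigma m$ by the conjugate $\sigma\cL_m$. This conjugate is a framed lift for the spectral algebra of $\sigma m$ and the lifting $\sigma\cX$. Its holonomy lies in $\sigma\Lambda=\Lambda$, so it is normalized. Thus
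\[
V_{\sigma\rho}\simeq\bS_{\cX+\mu(\sigma)}(\sigma m)
\]
as framed vector bundles.

We now shrink the neighbourhood and the subgroup. Then $\sigma m$ is as close to $m_0$ as we wish, and by \ref{sss:KS}, $\mu(\sigma)$ is as close to $0$ as we wish. Proposition \ref{p:lifting} gives $V_{\sigma\rho}\simeq\bS_\cX(\varphi_{\mu(\sigma)}(\sigma m))$, which is the required formula. \qed

This proof, like that of proposition \ref{p:lifting}, applies without change to Artin points.
\end{secnumber}

\begin{secnumber}\label{sss:proof-sen}
\textit{Proof of corollary \ref{c:sen}.} Here $\mu(\sigma)=0$. Using the chosen generator of $\Zp(1)$, we identify $\RD$ with the base change of the corresponding $K$-space for Higgs fields with values in $\Omega^1_X$.

Since $\overline K$ is dense in $\bC$, the point $\bH(\rho_0)$ has arbitrarily small affinoid neighbourhoods $U'=\Spa(D\hot_{K'}\bC)$, where $D$ is an affinoid algebra over a finite extension $K'$ of $K$. Such a neighbourhood is stable under scaling by all $t$ close to $1$. After enlarging $K'$, it is therefore stable under $G_{K'}$. Take $U'$ small enough, and enlarge $K'$ again. Theorems \ref{t:main}(i) and \ref{t:galois} then give a neighbourhood $U$ of $\rho_0$ and a $G_{K'}$-equivariant isomorphism
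\[
\cO(U)\simeq D\hot_{K'}\bC.
\]
An element $\sigma$ acts on functions by $(\sigma f)(m)=\sigma(f(\sigma^{-1}m))$. For $f\in D$, this gives
\[
(\sigma f)(E,\theta)=f(E,\chi(\sigma)\theta).
\]
So $G_{K'}$ preserves $D$ and acts on it analytically through the cyclotomic character. In other words, $D$ is a Sen module for $\cO(U)$ (cf.\ \cite{Sen}). The Sen operator is the $\bC$-linear extension of
\[
f\longmapsto\lim_{\chi(\sigma)\to1}\frac{\sigma f-f}{\log\chi(\sigma)}=\frac{d}{dt}\Big|_{t=1}f(E,t\theta).
\]
This is the generator of the scaling. By theorem \ref{t:integrable}(iii), it induces $e_\cX$ on $\MB$. \qed
\end{secnumber}

\end{document}
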